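\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\pa}{\parallel}
\newcommand{\inn}{{\rm in}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{cor}{Corollary}

\begin{document}

\title[The Lane-Emden equation in the half-space without stability]{The Lane-Emden equation in the half-space without stability: a Liouville theorem and counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix $d\ge1$ and $p>1$, and write $\R^d_+=\{x\in\R^d: x_d>0\}$. This paper is about nonnegative solutions $u\in C^2(\R^d_+)\cap C(\overline{\R^d_+})$ of the Dirichlet problem
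\begin{equation}\label{LE}
\left\{\begin{aligned}-\Delta u&=u^p&&\text{in }\R^d_+,\\ u&=0&&\text{on }\partial\R^d_+.\end{aligned}\right.
\end{equation}
A well-known conjecture, recalled in \cite{DFP}, predicts that $u=0$ for all $d$ and $p$.

Gidas and Spruck \cite{GS} proved it for
$$p\le p_S(d)=\frac{d+2}{(d-2)_+}.$$
To our knowledge, every result beyond this exponent makes an additional assumption on $u$. Bounded solutions were treated by Dancer \cite{D} and Farina \cite{F} in larger ranges of $p$, and by Chen, Lin and Zou \cite{CLZ} for all $p$. Sirakov and Souplet \cite{SS} allowed some growth. Dupaigne, Sirakov and Souplet \cite{DSS} excluded solutions that are monotone in $x_d$, hence also those that are bounded on strips. Dupaigne, Farina and Petitt \cite{DFP} excluded all nontrivial solutions, of any sign, that are stable outside a compact set. Their theorem also holds in the cones
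\begin{equation}\label{cone}
\Omega=\{r\theta: r>0,\ \theta\in A\},\qquad A\subseteq\mathbb S^{d-1}_+\text{ a $C^{2,\gamma}$ domain, star-shaped about the north pole.}
\end{equation}
Very recently, Li and Souplet \cite{LS} and Cheng, Huang and Zou \cite{CHZ} obtained half-space theorems for the Lane-Emden system, still under monotonicity and stability outside a compact set respectively.

Our first result removes the stability assumption of \cite{DFP} for nonnegative solutions when $p>5$.

\begin{theorem}\label{thm1}
Let $d\ge3$ and $p>5$. Let $\Omega$ be $\R^d_+$ or, more generally, a cone as in \eqref{cone}. If $u\in C^2(\Omega)\cap C(\overline\Omega)$ is nonnegative, $-\Delta u=u^p$ in $\Omega$ and $u=0$ on $\partial\Omega$, then $u=0$.
\end{theorem}

Our second result shows that the assumption cannot be removed in general: the conjecture is false.

\begin{theorem}\label{thm2}
For every $d\ge5$ there is $\eps_d>0$ such that \eqref{LE} has a positive solution $u\in C^2(\overline{\R^d_+})$ whenever $p_S(d)<p<p_S(d)+\eps_d$.
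\end{theorem}

So, for $d\ge5$, the theorem of Gidas and Spruck stops exactly at the first exponent beyond which solutions appear.

\begin{cor}\label{cor1}
If $d\le3$, the conjecture is true for all $p>1$. If $d\ge5$, it is false for $p_S(n)<p<p_S(n)+\eps_n$, for each integer $n$ with $5\le n\le d$.
\end{cor}

\begin{remark}
We do not obtain a complete classification. The range $p_S(d)<p\le5$ remains open for $d=4$, and it remains open outside the above intervals for $d\ge5$. In particular, we do not know whether the number $5$ in Theorem \ref{thm1} is optimal.
\end{remark}

In \cite{DFP}, stability supplies the energy bounds on which the blow-down analysis rests. The main step towards Theorem \ref{thm1} is that, for $p>5$, these bounds hold for \emph{every} nonnegative solution (Propositions \ref{interior} and \ref{boundary}). We use Pacard's monotonicity formula and regularity theory \cite{P}, and defect measures as in Wang and Wei \cite{WW}, where an energy bound is a hypothesis. The link between the rank of a divergence-free measure and its dimension is known, see \cite{ADHR}. Once the bounds are available, we follow the scheme of \cite{DFP}, with the Poho\v{z}aev identity of Bidaut-V\'eron, Ponce and V\'eron \cite{BVPV}.

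The solutions of Theorem \ref{thm2} consist of infinitely many chains of bubbles. Each chain behaves like a string under tension, and the boundary attracts it. Chain $j+1$ is much finer and tighter than chain $j$. It passes just beneath chain $j$ and bends it into a shallow V, so that both ends of chain $j$ move away from the boundary. Chain $j+2$ does the same for chain $j+1$, and so on, with the crossings going to infinity. The reduction near a bubble is classical, see \cite{R} and, for slightly supercritical exponents, \cite{DFM}. Infinite lattices of bubbles appear in \cite{LWX}. Chains of bumps with balanced forces appear, for $\Delta u-u+u^p=0$, in \cite{M,AMPW}.

\section{Proof of Theorem \ref{thm1}}

In this section $d\ge3$, $p>5$, and all solutions are classical and nonnegative. Set
$$\alpha=\frac2{p-1}\in\Big(0,\frac12\Big),\qquad k=d-2-2\alpha\in(d-3,d-2),\qquad e(u)=|\nabla u|^2+u^{p+1}.$$
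The scaling $u_\lambda(x)=\lambda^\alpha u(\lambda x)$ preserves the equation and the quantities
$$\Theta(x,r)=r^{-k}\int_{B_r(x)}e(u),\qquad m(x,r)=r^{-k-\alpha}\int_{B_{4r}(x)}u^p .$$
Testing the equation with a large power of a cutoff function gives the classical bound
\begin{equation}\label{mass}
m(x,r)\le C(d,p)\quad\text{for every solution in }B_{8r}(x).
\end{equation}
The tensor $\mathbb T(u)=\nabla u\otimes\nabla u-\big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}\big){\rm Id}$ is divergence free. A solution $u$ as in Theorem \ref{thm1} is $C^2$ in $\overline\Omega\setminus\{0\}$, and so
\begin{equation}\label{poho}
\int_\Omega\mathbb T(u):\nabla X=\frac12\int_{\partial\Omega}u_\nu^2\,X\cdot\nu\qquad\text{for all }X\in C^1_c(\R^d\setminus\{0\};\R^d).
\end{equation}
Here $\nu$ is the outer unit normal. Since $A$ is star-shaped, $\nu_d\le0$ (see \cite[Lemma 10]{DFP}).

\subsection{Monotonicity formula}
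Let $\Omega_\lambda=\Omega\cap B_\lambda$ and
$$E(u;\lambda)=\lambda^{-k}\int_{\Omega_\lambda}\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)+\frac\alpha2\lambda^{-k-1}\int_{\Omega\cap\partial B_\lambda}u^2 .$$
By \cite[Lemma 5]{DFP}, which does not use stability,
\begin{equation}\label{mono}
\frac{dE}{d\lambda}(u;\lambda)=\lambda^{-k}\int_{\Omega\cap\partial B_\lambda}\Big(\partial_ru+\frac{\alpha u}r\Big)^2 .
\end{equation}
The same formula holds for solutions in a ball, with $B_\lambda$ in place of $\Omega_\lambda$ \cite{P}. In both cases $u$ is bounded near $0$, so $\liminf_{\lambda\to0}E\ge0$. Hence $E\ge0$. If $E(u;\lambda)=0$, then $u$ is bounded and homogeneous of degree $-\alpha$ in $\Omega_\lambda$, so it vanishes there. Averaging $E$ over $(\lambda,2\lambda)$ and using H\"older's inequality, we also get
\begin{equation}\label{Eup}
E(u;\lambda)\le C\big(t+t^{\frac2{p+1}}\big),\qquad\text{where }t=\lambda^{-k}\int_{\Omega_{2\lambda}}e(u).
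\end{equation}
The next lemma goes back to \cite{P}.

\begin{lemma}\label{epsreg}
There are $\eps_0,C>0$ such that a solution in $B_r(x)$ with $\Theta(x,r)\le\eps_0$ satisfies $u\le Cr^{-\alpha}$ in $B_{r/4}(x)$.
\end{lemma}
\begin{proof}
Otherwise there are solutions $u_n$ in $B_1$ with $\int_{B_1}e(u_n)\to0$ and $\sup_{B_{1/4}}u_n\to\infty$. Let $y_n$ maximize $(\frac12-|y|)^\alpha u_n(y)$ over $\overline B_{1/2}$, and put $\lambda_n=u_n(y_n)^{-1/\alpha}$. The functions $\lambda_n^\alpha u_n(y_n+\lambda_n\cdot)$ are bounded by $2^\alpha$ on balls that exhaust $\R^d$. A subsequence converges in $C^2_{loc}$ to a solution $v$ with $v(0)=1$. By \eqref{mono} and \eqref{Eup}, $E(v;1)\le\limsup E(u_n(y_n+\cdot);\frac14)=0$. So $v=0$ in $B_1$, which is absurd.
\end{proof}

\subsection{\textit{A priori} estimates in the interior}
The following lemma is the place where $p>5$ is essential.

\begin{lemma}\label{defect}
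Let $u_n$ be solutions in $B_2$ and let $\Theta_n>0$. Assume that $\Theta_n^{-1/2}u_n\to0$ in $L^1(B_2)$, and that the measures $\Theta_n^{-1}e(u_n)\,dx$ have bounded mass and converge weakly to $\mathfrak e$ in $B_2$. Then, for $\mathfrak e$-a.e.\ $x$ and all $\beta\in(0,d-2)$, we have $\mathfrak e(B_s(x))=o(s^\beta)$ as $s\to0$.
\end{lemma}
\begin{proof}
The sequence $\Theta_n^{-1/2}u_n$ is bounded in $H^1(B_2)$, so it tends to $0$ in $L^2(B_2)$. For a test function $\psi$,
\begin{equation}\label{equi}
\int\big(|\nabla u_n|^2-u_n^{p+1}\big)\psi=\frac12\int u_n^2\Delta\psi .
\end{equation}
Thus $\Theta_n^{-1}|\nabla u_n|^2$ and $\Theta_n^{-1}u_n^{p+1}$ both converge to $\mathfrak e/2$. Along a subsequence, $\Theta_n^{-1}\mathbb T(u_n)$ converges to a divergence-free measure $\frac12V\mathfrak e$, where
$$V(x)=M(x)-\frac{p-1}{2(p+1)}{\rm Id},\qquad M=M^T\ge0,\qquad{\rm tr}\,M=1 .$$
Since $p>5$, we have $\frac{p-1}{2(p+1)}>\frac13$. So $M$ has this number as an eigenvalue at most twice, and ${\rm rank}\,V\ge d-2$.

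Let $x$ be a Lebesgue point of $V$ with respect to $\mathfrak e$. It is enough to show that $\mathfrak e(B_s(x))=O(s^\beta)$ for each $\beta<d-2$. Suppose not, and fix $\theta\in(0,\frac14)$. Then there are $s_i\to0$ with $\mathfrak e(B_{\theta s_i}(x))\ge\theta^\beta\mathfrak e(B_{s_i}(x))>0$. A subsequence of $\mathfrak e(x+s_i\cdot)/\mathfrak e(B_{s_i}(x))$ converges in $B_1$ to a measure $\tau$ with
$$\tau(B_1)\le1,\qquad\tau(\overline B_\theta)\ge\theta^\beta,\qquad V(x)\nabla\tau=0 .$$
So $\tau$ is invariant, inside $B_1$, under translations along the range of $V(x)$. The ball $B_1$ contains $c\,\theta^{2-d}$ disjoint translates of $\overline B_\theta$ in these directions, with $c=c(d)>0$. Hence $c\,\theta^{2-d+\beta}\le1$, which fails for small $\theta$.
\end{proof}

We deduce a special case of the compactness theorem of \cite{WW}.

\begin{lemma}\label{noconc}
Let $u_n$ be solutions in $B_2$ with $\int_{B_2}e(u_n)\le C$ and $u_n\to0$ in $L^1(B_2)$. Then $u_n\to0$ in $C^1_{loc}(B_2)$.
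\end{lemma}
\begin{proof}
We may assume that $e(u_n)\,dx\rightharpoonup\mathfrak e$. Call $x$ good if $\mathfrak e(\overline B_s(x))<\eps_0s^k$ for some ball $\overline B_s(x)\subset B_2$. Near a good point, $u_n$ is bounded by Lemma \ref{epsreg}, so $u_n\to0$ in $C^1$ and $\mathfrak e$ vanishes there. By Lemma \ref{defect} with $\beta=k$, $\mathfrak e$-almost every point is good. Hence $\mathfrak e=0$, and then every point is good.
\end{proof}

\begin{prop}\label{interior}
Every solution in a neighbourhood of $\overline B_{8r}(x)$ satisfies $\Theta(x,r)\le C(d,p)$.
\end{prop}
\begin{proof}
Suppose that $u_n$ are solutions near $\overline B_8$ with $\Theta(0,1)\to\infty$. For fixed $n$, the pairs $(y,s)$ with $B_{8s}(y)\subset B_8$ and $\Theta(y,s)\ge1$ form a compact set, because $e(u_n)$ is bounded and $k<d$. Choose such a pair maximizing $\Theta(y,s)^{1/4}/m(y,s)$. By \eqref{mass}, the maximum tends to infinity with $n$. Rescale so that the chosen pair becomes $(0,1)$, and keep the name $u_n$. Then $\Theta_n:=\Theta(0,1)\ge1$ and $m_n:=m(0,1)\le C$ satisfy $\Theta_n^{1/4}/m_n\to\infty$. By maximality, for $y\in B_2$ and $s\le\frac12$,
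\begin{equation}\label{select}
\Theta(y,s)<1\qquad\text{or}\qquad\Theta(y,s)^{1/4}\le\Theta_n^{1/4}\,\frac{m(y,s)}{m_n}.
\end{equation}
Taking $s=\frac12$ and covering $B_2$, we find $\int_{B_2}e(u_n)\le C\Theta_n$. If $\Theta_n$ were bounded along a subsequence, then $m_n\to0$, and Lemma \ref{noconc} would contradict $\Theta_n\ge1$. So $\Theta_n\to\infty$, while $u_n$ is bounded in $L^1(B_2)$.

Along a subsequence, Lemma \ref{defect} applies and gives a measure $\mathfrak e$ with $\mathfrak e(\overline B_1)\ge1$. Also, $m_n^{-1}u_n^p\one_{B_4}\,dx$ converges to a probability measure $\mathfrak m$. From \eqref{select},
$$\mathfrak e(B_s(y))^{1/4}\le s^{-\frac{3k}4-\alpha}\,\mathfrak m(\overline B_{4s}(y))\qquad\text{for }y\in\overline B_1,\ s\le\tfrac12 .$$
Since $d-2=k+2\alpha$, we can fix $\beta\in(k+\frac43\alpha,d-2)$. By Lemma \ref{defect}, there are $s_0>0$ and $G\subset\overline B_1$ with $\mathfrak e(G)>0$ such that $\mathfrak e(B_s(y))\le s^\beta$ for $y\in G$ and $s<s_0$. Let $(y_i)$ be a maximal $s$-separated subset of $G$. The balls $B_s(y_i)$ cover $G$, and the balls $\overline B_{4s}(y_i)$ have bounded overlap. Therefore
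$$\mathfrak e(G)\le s^{3\beta/4}\sum_i\mathfrak e(B_s(y_i))^{1/4}\le Cs^{\frac34(\beta-k)-\alpha}.$$
The right-hand side tends to $0$ with $s$, a contradiction.
\end{proof}

\begin{lemma}\label{harnack}
Every solution in $B_{20r}(x)$ satisfies $\fint_{B_r(x)}e(u)\le Cr^{-2}\big(\inf_{B_r(x)}u\big)^2$.
\end{lemma}
\begin{proof}
Take $x=0$, $r=1$, and let $\iota=\inf_{B_1}u$. Proposition \ref{interior} gives $\int_{B_2}e(u)\le C$, and the weak Harnack inequality gives $\int_{B_2}u\le C\iota$. By Lemma \ref{noconc}, there is $\iota_0>0$ such that $\iota\le\iota_0$ implies $u\le1$ in $B_{3/2}$. In that case, estimates for the linear equation $-\Delta u=u^{p-1}u$ yield $e(u)\le C\iota^2$ in $B_1$. If $\iota>\iota_0$, the bound $\int_{B_2}e(u)\le C$ suffices.
\end{proof}

\subsection{\textit{A priori} estimates up to the boundary}
Let $\rho(x)=\dist(x,\partial\Omega)$ and $D_t=\Omega\cap\{1-t<|x|<2+t\}$.

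\begin{prop}\label{boundary}
There is $C=C(d,p,A)$ such that every $u$ as in Theorem \ref{thm1} satisfies, for all $R,h>0$,
$$\int_{\Omega_R}e(u)\le CR^k\qquad\text{and}\qquad\int_{D_0\cap\{\rho<h\}}e(u)\le Ch .$$
\end{prop}
\begin{proof}
Let $0\le t<t'\le\frac12$, and let $h\le(t'-t)/6$ be small, depending on $A$. Take $x\in D_{t+h}$ with $\rho(x)<2h$, and let $\pi(x)$ be its nearest point on $\partial\Omega$. Put $r=\rho(x)/20$. Comparing $u$ with a radial harmonic function in $B_{20r}(x)\setminus B_r(x)$, we get $\inf_{B_r(x)}u\le Cr|u_\nu(\pi(x))|$. By Lemma \ref{harnack},
$$\fint_{B_{\rho(x)/20}(x)}e(u)\le Cu_\nu(\pi(x))^2 .$$
We integrate this in $x$. A point $z$ belongs to $B_{\rho(x)/20}(x)$ for every $x\in B_{\rho(z)/21}(z)$, so Fubini's theorem gives the first inequality in
\begin{equation}\label{layer}
\int_{D_t\cap\{\rho<h\}}e(u)\le Ch\int_{\partial\Omega\cap\overline D_{t+3h}}u_\nu^2\le\frac{Ch}{t'-t}\int_{D_{t'}}e(u).
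\end{equation}
The second one is \eqref{poho}, with $X$ equal to a radial cutoff function times a fixed $C^1$ extension of $\nu$.

Covering $D_t\cap\{\rho\ge h\}$ by balls of radius $h/10$, we see from Proposition \ref{interior} that this set carries energy at most $Ch^{k-d}$. Choosing for $h$ a small fixed multiple of $t'-t$, we obtain
$$\int_{D_t}e(u)\le\frac12\int_{D_{t'}}e(u)+C(t'-t)^{k-d}.$$
These integrals are finite, so the usual iteration \cite[Ch.~V, Lemma 3.1]{G} gives $\int_{D_{1/4}}e(u)\le C$. The second claim now follows from \eqref{layer} with $t=0$ and $t'=\frac14$. For the first, apply the bound to $u_\lambda$ and sum over dyadic annuli, recalling that $k>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\subsubsection{The case $d=3$}
Here $k<1$. Use \eqref{poho} with $X=\psi e_d$, where $\psi$ is a standard cutoff function equal to $1$ on $B_R\setminus B_{2s}$ and to $0$ outside $B_{2R}\setminus B_s$. By Proposition \ref{boundary}, and by Caccioppoli's inequality near the vertex,
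$$\int_{\partial\Omega}u_\nu^2|\nu_d|\psi\le CR^{k-1}+\frac Cs\int_{\Omega_{2s}\setminus\Omega_s}e(u)\le CR^{k-1}+C\sup_{\Omega_{4s}}\big(u^2+s^2u^{p+1}\big).$$
Let $R\to\infty$ and $s\to0$. Since $u$ is continuous and $u(0)=0$, we get $u_\nu\nu_d=0$ on $\partial\Omega\setminus\{0\}$. Now $\nu_d\not\equiv0$, because $\int_{\partial A}\nu_d=-(d-1)\int_A\theta_d<0$. So $u=0$ by Hopf's lemma.

\subsubsection{The case $d\ge4$}
Here $k>1$. By Proposition \ref{boundary} and \eqref{Eup}, $E(u;\cdot)$ is bounded. Hence \eqref{mono} gives
\begin{equation}\label{homog}
r\partial_ru_\lambda+\alpha u_\lambda\to0\quad\text{in }L^2(D_0)\text{ as }\lambda\to\infty .
\end{equation}
Any sequence $\lambda\to\infty$ therefore has a subsequence along which $u_\lambda$ converges, weakly in $H^1(D_0)$ and strongly in $L^2(D_0)$, to some $u_\infty=r^{-\alpha}v(\theta)$. Take $0\le\psi\in C^\infty_c(1,2)$ and set
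$$\tau=e_d-\theta_d\theta,\qquad X=\psi(r)\tau,\qquad w=\frac{\psi(r)\theta_d}r,\qquad J=\int_\Omega\frac{wu_\infty^2}{r^2},\qquad I=\lim\int_\Omega w|\nabla u_\lambda|^2 ,$$
the last limit being taken along a further subsequence. On $\partial\Omega$ we have $X\cdot\nu=\psi\nu_d\le0$. So \eqref{poho} yields
$$\int_\Omega\Big(\psi'-\frac\psi r\Big)\partial_ru_\lambda\,\tau\cdot\nabla u_\lambda-\int_\Omega w\big(|\nabla u_\lambda|^2-|\partial_ru_\lambda|^2\big)+(d-1)\int_\Omega w\Big(\frac{|\nabla u_\lambda|^2}2-\frac{u_\lambda^{p+1}}{p+1}\Big)\le0 .$$
In the first integral we use \eqref{homog} and integrate by parts, with ${\rm div}\,\tau=-(d-1)\theta_d/r$. Its limit is $\frac12\alpha(d-1)kJ$. Next, $\int w|\partial_ru_\lambda|^2\to\alpha^2J$. Finally, \eqref{equi} holds with the test function $w$, and gives
$$\int_\Omega wu_\lambda^{p+1}\to I-\frac12\int_\Omega u_\infty^2\Delta w=I+\Big(\alpha k+\frac{d-1}2\Big)J .$$
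Collecting terms, with $\frac1{p+1}=\frac\alpha{2+2\alpha}$, we arrive at
$$\frac{k-1}{2+2\alpha}\Big[I+\alpha\Big(\frac{d-1}2-\alpha\Big)J\Big]\le0 .$$
Thus $I=J=0$, and $\int we(u_\lambda)\to0$. Since the sequence and $\psi$ were arbitrary, $e(u_\lambda)\to0$ in $L^1_{loc}(D_0)$ as $\lambda\to\infty$. By scaling, the same holds in $L^1_{loc}(\Omega)$. The two bounds of Proposition \ref{boundary} then give $\int_{\Omega_2}e(u_\lambda)\to0$. By \eqref{Eup}, $E(u;\lambda)\to0$. Being nonnegative and nondecreasing, $E(u;\cdot)$ vanishes identically, and so $u=0$.\hfill\qed

\section{Proof of Theorem \ref{thm2}}

Let $N=d-2\ge3$, $p_0=p_S(d)$, $\jap y=(1+|y|^2)^{1/2}$ and $\I f(x)=\int|x-y|^{-N}f(y)\,dy$. The bubble $U=\jap y^{-N}$ satisfies $U=\I(c_*U^{p_0})$, where $c_*\int U^{p_0}=1$. For small $\mu>0$ we set
$$S=\sum_{n\in\mathbb Z\setminus\{0\}}|n|^{-N},\qquad\kappa=\frac{(p_0+1)S}{c_*\int U^{p_0+1}},\qquad p=p_0+\kappa\mu^N,\qquad\omega=c_*\mu^{N(p-1)-2}\le c_*\mu^2 .$$
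As before $\alpha=\frac2{p-1}$, which is now slightly less than $N/2$. Let $\bar x$ be the reflection of $x$ across $\partial\R^d_+$. We look for a locally bounded $f\ge0$, not identically zero and vanishing outside $\R^d_+$, such that
\begin{equation}\label{goal}
u(x)=\I f(x)-\I f(\bar x)\qquad\text{and}\qquad f=\omega u^p\quad\text{in }\R^d_+ .
\end{equation}
Then $u>0$, $u\in C^2(\overline{\R^d_+})$ by elliptic regularity, and a constant multiple of $u$ solves \eqref{LE}.

The construction involves constants $H,K\ge1$ and $\delta\le\frac1{100}$, to be chosen in terms of $d$ only, and a large integer $j_0$. Constants $c,C$ and those implied by $O(\cdot)$ and $\asymp$ depend only on $d$ and $H$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $\mu+1/j_0\to0$, for fixed $H,K,\delta$, uniformly in all other variables. We always take $\mu+1/j_0$ small enough.

\subsection{A single bubble}
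Let $R=1/(10\mu)$, $Z_0=\frac N2U+y\cdot\nabla U$, and $Z_l=\partial_lU$ for $1\le l\le d$.

\begin{lemma}\label{bubble}
To each $g\in L^\infty(B_R)$ with $\|g\|_\infty\le2H\mu^N$ one can associate $\beta=(\beta_0,\dots,\beta_d)$ and a function $F=F[g]\ge0$ such that
$$F=c_*\one_{B_R}|\I F+g|^p+\one_{B_1}\sum_{l=0}^d\beta_lZ_l ,$$
with the following properties.
\begin{enumerate}[(i)]
\item $F\le C\jap y^{-d-2}$ and $|F-c_*U^{p_0}|\le C\mu\jap y^{-d-1}$. In particular $\I F=(1+O(\mu))U$.
\item For two data $g,\tilde g$, we have $|\beta-\tilde\beta|\le C\|g-\tilde g\|_\infty$ and $|F-\tilde F|\le C\mu^{1-N}\jap y^{-d-1}\|g-\tilde g\|_\infty$.
\item If $\mu^{-N}g=\eta+o(1)$ on each compact set, for a number $\eta$, then $\hat\beta:=\frac2N\mu^{-N}\beta_0\int_{B_1}Z_0^2=\eta-S+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V=c_*p_0U^{p_0-1}$, a multiple of $\jap y^{-4}$. Let $Y$ be the space of continuous functions with $\|\phi\|_Y=\sup\jap y|\phi|<\infty$. Since $d>4$, $\I$ maps functions that are $O(\jap y^{-4})$ to Lipschitz functions that are $O(\jap y^{-2})$. So $\phi\mapsto\I(V\phi)$ is compact on $Y$. Its fixed points decay like $|y|^{-N}$, by iteration. By the nondegeneracy of the bubble \cite{R,BE}, they are exactly the linear combinations of $Z_0,\dots,Z_d$. Given $\mathcal E=O(\jap y^{-4})$, consider the problem
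\begin{equation}\label{lin}
\phi=\I\Big(V\phi+\mathcal E+\one_{B_1}\sum_l\beta_lZ_l\Big),\qquad\int_{B_1}\phi Z_l=0\quad(0\le l\le d).
\end{equation}
Multiplying by $VZ_l$ gives $\beta_l\int_{B_1}Z_l^2=-\int\mathcal EZ_l$. Thus $\mathcal E=0$ forces $\beta=0$ and $\phi=0$. By the Fredholm alternative, \eqref{lin} has a unique solution, and $\|\phi\|_Y+|\beta|\le C\|\jap y^4\mathcal E\|_\infty$.

We want $\I F=U+\phi$. This is \eqref{lin} with
$$\mathcal E=c_*\one_{B_R}|U+\phi+g|^p-c_*U^{p_0}-V\phi .$$
For $\phi=0$ we have $|\mathcal E|\le C\mu^N\jap y^{-4}$. If $\|\phi\|_Y\le C\mu^N$, then $|\phi|+|g|\le CU$ in $B_R$. So $\partial_\phi\mathcal E$ and $\partial_g\mathcal E$ are $O(\jap y^{-4})$, and $\partial_\phi\mathcal E=o(1)$ on compact sets. Hence $\sup\jap y^3|\partial_\phi\mathcal E|=o(1)$. The contraction principle gives a solution with $\|\phi\|_Y+|\beta|\le C\mu^N$, depending on $g$ in a Lipschitz way. In $B_R$ we obtain
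$$|F-c_*U^{p_0}|\le C\mu^N\jap y^{-4},\qquad|F-\tilde F|\le C\jap y^{-4}\|g-\tilde g\|_\infty,\qquad\jap y^{-4}\le C\mu^{1-N}\jap y^{-d-1}.$$
This yields (i), (ii) and $F\ge0$.

In case (iii), $\mu^{-N}\mathcal E=\kappa c_*U^{p_0}\log U+\eta V+o(1)$ on compact sets, and $|\mu^{-N}\mathcal E|\le C\jap y^{-4}$. We conclude by dominated convergence, since
$$\int VZ_0=\lim_{|y|\to\infty}|y|^NZ_0=-\frac N2,\qquad\int U^{p_0}Z_0\log U=\frac N{2(p_0+1)}\int U^{p_0+1}.\qedhere$$
\end{proof}

\subsection{The network of chains}
For $j\ge j_0$, define
$$\ell_j=e^{-j^3},\qquad\lambda_j=\ell_j^{N-1-\alpha},\qquad\sigma_j=\lambda_{j+1}/\lambda_j .$$
These will be the spacing of the bubbles in chain $j$, its mass per unit length, and the order of its slope. For small $\mu$ we have $\alpha\ge\frac54$ and $\frac12\le N-1-\alpha\le\alpha-\frac12$. Consequently
\begin{equation}\label{scales}
\sigma_{j+1}=o(\sigma_j),\qquad(\ell_j/\ell_{j-1})^\alpha=o(\sigma_j),\qquad\ell_j^{\alpha-1}=o(\sigma_j^{2N+1}),\qquad\sum_j\lambda_j\sigma_j^{-2N}=o(1).
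\end{equation}
Let $\be_j$ run cyclically through the horizontal vectors $e_1,e_2,e_3$. Put $O_{j_0}=2e_d$ and $O_{j+1}=O_j+\be_j-(2\sigma_j/K+\ell_j)e_d$. Chain $j$ will follow a curve $\Sigma_j=\{O_j+t\be_j+\gamma_j(t):t\in\R\}$, where the unknown $\gamma_j:\R\to\be_j^\perp$ satisfies
\begin{equation}\label{curve}
\gamma_j(0)=0,\qquad\gamma_j(1)=-\frac{2\sigma_j}Ke_d,\qquad{\rm Lip}\,\gamma_j\le K\sigma_j,\qquad\gamma_j(t)\cdot e_d\ge\frac{\sigma_j}K(|t|-8).
\end{equation}
An example is $\gamma_j(t)=\frac{2\sigma_j}K(|t-1|-1)e_d$. All these curves lie in $\{x_d>1\}$. Only finitely many of them meet a given bounded set, because the line $O_j+\R\be_j$ is at distance at least $(j-j_0)/3-1$ from the origin and $j\sigma_j\to0$. Set
$$r_j=\ell_j+\dist(\cdot,\Sigma_j),\qquad W_j=\lambda_jr_j^{1-N},\qquad W=\sum_jW_j,\qquad\varrho_j(x)=\sigma_j^2(1+|x-O_j|),$$
and let $\mathcal T_j$ be the tube $\{\dist(\cdot,\Sigma_j)<\ell_j/2\}$. Note that $\varrho_{j+1}\le\varrho_j$.

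\begin{lemma}\label{geom}
\begin{enumerate}[(i)]
\item If $x\in\Sigma_j$ and $y\in\Sigma_{j+1}$ have parameters $t$ and $t'$, then
$$x-y=(t-1)\be_j-t'\be_{j+1}+\ell_je_d+o(1)(|t-1|+|t'|).$$
\item We have $r_j\ge\varrho_j$ on $\{x_d\le0\}$, and on $\mathcal T_i$ whenever $|i-j|\ge2$.
\item $W\le C\max_jW_j$, and $\sum_{i\ne j}W_i=o(\ell_j^{-\alpha})$ in $\mathcal T_j$. In particular the tubes are disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (i) is immediate from \eqref{curve}. Let $x\in\Sigma_j$ have parameter $t$. We claim that
\begin{equation}\label{sep}
|x-y|\ge\frac{c\,\sigma_j}K(1+|t|)\qquad\text{if }y_d\le0,\text{ or if }y\in\Sigma_i\text{ with }i\ge j+2 .
\end{equation}
The first case follows from $x_d\ge1+\sigma_j|t|/K$. In the second, the parameter $t'$ of $y$ satisfies $|t'|\le|x-y|+2|t|+2(i-j)$. Hence $|\gamma_i(t')|\le o(\sigma_j)(|x-y|+1+|t|)$. If $|t|\ge16$, then $x_d-y_d\ge\sigma_j|t|/(2K)-|\gamma_i(t')|$, and \eqref{sep} follows. If $|t|\le16$, we use that the lines $O_j+\R\be_j$ and $O_i+\R\be_i$ are at distance at least $1$. Indeed, one of the coordinates along $\be_{j+1}$, $\be_{j+2}$ takes two different constant integer values on them. So $|x-y|\ge\frac12$, and \eqref{sep} is proved.

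By \eqref{sep} and the triangle inequality, $r_j\ge\varrho_j$ on $\{x_d\le0\}$, and $r_j+r_i\ge2\varrho_j\ge\varrho_j+\varrho_i$ everywhere if $i\ge j+2$. Thus, at a given point, $r_j<\varrho_j$ holds for at most two indices, which are consecutive. Since $r_i<\varrho_i$ in $\mathcal T_i$, (ii) follows.

If $i\ge j_0+2N$ and $r_i(x)\ge\varrho_i(x)$, then at $x$
$$W_i/W_{j_0}\le(3i)^{N-1}\sigma_i^{2-2N}\,\sigma_{i-1}\cdots\sigma_{i-2N}\le\sigma_i ,$$
because each of the last $2N$ factors is $\sigma_i^{1-o(1)}$. Hence $W\le(2N+3)\max_jW_j$. Finally, in $\mathcal T_j$ we have $W_{j-1}\le\ell_{j-1}^{-\alpha}$, $W_{j+1}\le C\sigma_j\ell_j^{-\alpha}$ by (i), and $W_i\le\lambda_i\sigma_i^{-2N}$ for $|i-j|\ge2$ by (ii).
\end{proof}

We will often work in the \emph{units of chain $j$}. This means that we replace $x$ by $(x-O_j)/\ell_j$, and multiply potentials ($u$, $W$, \dots) by $\ell_j^\alpha$ and sources ($f$, \dots) by $\ell_j^{\alpha+2}$. The equation is unchanged. We then drop the index $j$, and write $x=(x_\pa,x_\perp)$ for the components along $\be=\be_j$ and $\be^\perp$. In these units the curve is the graph of $\gamma(t)=\gamma_j(\ell_jt)/\ell_j$, and $W_j=r^{1-N}$ with $r\asymp1+|x_\perp-\gamma(x_\pa)|$.

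Since $N\ge3$, we have $(N-1)p>(N-1)p_0>N+1$. Therefore
\begin{equation}\label{conv}
\int_{\R^{N+1}}|x_\perp-y_\perp|^{-b}\jap{y_\perp}^{-(N-1)p}\,dy_\perp\le C\jap{x_\perp}^{-b}\qquad\text{for }b\in\{N-2,N-1,N\}.
\end{equation}
Straightening the curve and integrating first along it, we deduce that, in any units,
\begin{equation}\label{pot}
\int|x-y|^{-N-s}W_j^p(y)\,dy\le CW_j(x)\,r_j(x)^{-s}\qquad\text{for }s\in\{0,1\}.
\end{equation}

The bubbles of chain $j$ are described, in its units, by unknowns $a_n,b_n\in[-\delta,\delta]$ and $z_n\in\be^\perp$ with $|z_n|\le\delta$, for $n\in\mathbb Z$. Set
$$t_0=0,\qquad t_{n+1}=t_n+1+b_n,\qquad\xi_n=(t_n,\gamma(t_n)+z_n),\qquad q_n=1+a_n,\qquad\Lambda_n=q_n^{1/(N-\alpha)} .$$
The balls $\mathcal B_n=B_{\Lambda_n/10}(\xi_n)$ have radius less than $\frac19$, are disjoint, and their doubles lie in $\mathcal T_j$. A \emph{configuration} is a choice of $\gamma_j$ and $(a_n,b_n,z_n)_{n\in\mathbb Z}$ for all $j\ge j_0$. Configurations form a compact convex set $\mathcal K$ for the product topology, with locally uniform convergence of the curves.

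\subsection{Solving the equation up to multipliers}
Fix a configuration, and let $h$ be a function on $\R^d_+$ with $|h|\le HW$. We build a source $f$ from $h$. Outside the balls of all chains, put $f=\omega|h|^p$. In a ball $\mathcal B_n$, in the units of its chain, put $f=f_{\mathcal B_n}$, where
$$f_{\mathcal B_n}(x)=\mu^{-N-2}\Lambda_n^{-\alpha-2}F[g](y),\qquad g(y)=\mu^N\Lambda_n^\alpha h(x),\qquad y=\frac{x-\xi_n}{\mu\Lambda_n}.$$
Lemma \ref{geom}(iii) ensures that $\|g\|_\infty\le2H\mu^N$. By Lemma \ref{bubble}(i),
\begin{equation}\label{point}
\int f_{\mathcal B_n}=q_n+O(\mu),\qquad\int|x-\xi_n|f_{\mathcal B_n}=O(\mu),\qquad\I f_{\mathcal B_n}=\frac{q_n+O(\mu)}{|x-\xi_n|^N}\quad\text{outside }\mathcal B_n .
\end{equation}
Let $u(x)=\I f(x)-\I f(\bar x)$ and $\tilde h=u-\sum_{\mathcal B}\one_{\mathcal B}\,\I f_{\mathcal B}$, the sum being over all balls.

\begin{lemma}\label{outer}
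For a suitable $H=H(d)$, the map $h\mapsto\tilde h$ is a contraction of $\{|h|\le HW\}$ for the norm $\|h/W\|_\infty$.
\end{lemma}
\begin{proof}
By \eqref{point}, the balls of chain $j$ that do not contain $x$ contribute at most $C_0W_j(x)$ to $\I f(x)$, with $C_0$ independent of $H$. The source outside the balls is at most $C\mu^2\sum_jW_j^p$, so by \eqref{pot} it contributes at most $C\mu^2W(x)$. The same bounds hold at $\bar x$, and $W(\bar x)\le W(x)$. Thus $|\tilde h|\le(C_0+C\mu^2)W$, and we take $H=2C_0$. By Lemma \ref{bubble}(ii) and the same summation, the Lipschitz constant is $O(\mu)$.
\end{proof}

From now on $h$ is the fixed point. Then $f\ge0$ is locally bounded, $u\in C^1$ is positive, $u=h\le HW$ outside the balls, and
\begin{equation}\label{mult}
f=\omega u^p+\mathfrak g\quad\text{in }\R^d_+ .
\end{equation}
Here $\mathfrak g$ is supported in the balls, and in $\mathcal B_n$ it is a positive multiple of $\one_{B_1}(y)\sum_l\beta_{n,l}Z_l(y)$. It remains to find a configuration for which all the multipliers $\beta_{n,l}$ vanish.

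\subsection{The force acting on a chain}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Define
$$\zeta_j=\chi\Big(\max_{i\ne j}\frac{W_i}{W_j}\Big),\qquad f_j=\zeta_jf,\qquad\Pi=\frac{\omega u^{p+1}}{p+1}\one_{\R^d_+},\qquad\Phi_j=f_j\nabla(u-\I f_j)+\Pi\nabla\zeta_j .$$
We think of $f_j$ as the mass of chain $j$, and of $\Phi_j$ as the density of the external force on it. Let $f_j^\inn$ be the sum of the $f_{\mathcal B}$ over chain $j$. By Lemma \ref{geom}(iii), $\zeta_j=1$ in $\mathcal T_j$, $\zeta_j=0$ in the other tubes, and
\begin{equation}\label{split}
0\le f_j-f_j^\inn\le C\mu^2W_j^p,\qquad0\le f-f_j\le\sum_{i\ne j}\big(f_i^\inn+C\mu^2W_i^p\big).
\end{equation}
By \eqref{point}, estimate \eqref{pot} also holds with $f_j^\inn$ in place of $W_j^p$, provided $x\notin\mathcal T_j$.

\begin{lemma}\label{force}
In the units of chain $j$, with $L=1/\ell_j$ and $\sigma=\sigma_j$,
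$$\int r|\Phi|=o(1),\quad\int|\Phi|\le C\sigma,\quad\int_{|x_\pa-L|>\sqrt L}|\Phi|=o(\sigma),\quad\int(\Phi\cdot e_d)_+=o(\sigma),\quad\int\Phi\cdot e_d\le-c\sigma .$$
\end{lemma}
\begin{proof}
We start in the original units. Fix $s\in\{0,1\}$ and let $J_{mn}=\lambda_m\lambda_n\int_{\Sigma_n}r_m^{s-N}$.

\emph{The first term of $\Phi_j$.} By \eqref{split} and \eqref{pot}, at points where $f_j\neq0$,
$$|\nabla(u-\I f_j)(x)|\le C\sum_{i\ne j}\lambda_ir_i(x)^{-N}+C\sum_i\lambda_ir_i(\bar x)^{-N}.$$
Now $r_i(x)^{-N}\le C\int_{\Sigma_i}|x-y|^{-N-1}\,d\mathcal H^1(y)$. Moreover, using $r_j(x)\le r_j(y)+|x-y|$ and \eqref{pot},
$$\int r_j(x)^sf_j(x)|x-y|^{-N-1}\,dx\le C\lambda_jr_j(y)^{s-N}\qquad\text{for }y\notin\mathcal T_j .$$
On the reflected curves we have $r_j\ge\varrho_j$. Fubini's theorem therefore gives
$$\int r_j^sf_j|\nabla(u-\I f_j)|\le C\sum_{i\ne j}J_{ji}+C\lambda_j\sigma_j^{-2N}.$$

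\emph{The second term.} Almost everywhere on $\{\nabla\zeta_j\ne0\}$, the maximum defining $\zeta_j$ is attained at some $i$ with $W\asymp W_i\asymp W_j$. Let $m=\min(i,j)$, $n=\max(i,j)$ and $\eta=(\lambda_n/\lambda_m)^{1/(N-1)}=o(1)$. At such a point $x$ we have $r_n\asymp\eta r_m$ and $|\nabla\zeta_j|\le C/r_n$. Let $y\in\Sigma_n$ have the same coordinate along $\be_n$ as $x$. Then $|x-y|\le2r_n(x)$, so $r_m(x)\asymp r_m(y)$. For given $y$, these points $x$ thus fill a set of $(N+1)$-dimensional measure at most $C(\eta r_m(y))^{N+1}$. Also $W_m^{p-1}r_m^2\le1$, since $(N-1)(p-1)\ge2$. So the index $i$ contributes to $\int r_j^s\Pi|\nabla\zeta_j|$ at most
$$C\mu^2\int_{\Sigma_n}(\eta r_m)^N\,W_m^2\,r_m^{s-2}=C\mu^2\eta\,J_{mn}.$$

\emph{Summation.} By Lemma \ref{geom}, $J_{mn}\le C\lambda_m\lambda_n\ell_{\min(m,n)}^{1+s-N}$ if $|m-n|=1$, and $J_{mn}\le C\lambda_m\lambda_n\sigma_m^{-2N}$ otherwise. Only indices $m\le j$ occur above. Passing to the units of chain $j$ divides the integrals by $\lambda_j\ell_j^{s-\alpha}$. Hence $\int r^s|\Phi|$ receives at most $C\sigma_j$ from $i=j+1$, at most $C(\ell_j/\ell_{j-1})^{\alpha-s}$ from $i=j-1$, and at most $C\ell_j^{\alpha-s}\sigma_j^{-2N}$ from everything else. With \eqref{scales}, the first two claims follow.

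Among the terms with $i=j+1$, all carry a factor $\mu^2$ except $\Phi^*=f_j^\inn\nabla\I f_{j+1}^\inn$. So $\int|\Phi-\Phi^*|=o(\sigma)$, and it remains to study
$$\Phi^*(x)=Nf_j^\inn(x)\int\frac{y-x}{|y-x|^{N+2}}f_{j+1}^\inn(y)\,dy .$$
In the units of chain $j$, every unit length of chain $j+1$ has mass $\asymp\sigma$. By Lemma \ref{geom}(i), for $x$ and $y$ in the supports of the two sources,
$$|x-y|\asymp1+|x_\pa-L|+|y\cdot\be_{j+1}|,\qquad x_d-y_d\ge\tfrac12-o(1)|x-y| .$$
The last three claims follow by integration.
\end{proof}

\subsection{Poho\v{z}aev-type identities along a chain}
We stay in the units of chain $j$. Let $\tau_n=t_n+\frac14$. The slab $Q_n=\{\tau_{n-1}<x_\pa<\tau_n\}$ contains $\mathcal B_n$, and the hyperplanes $\{x_\pa=\tau_n\}$ are at distance at least $\frac18$ from the balls of the chain. Let $\mathbf k(x)=Nx/|x|^{N+2}$. For an affine vector field $X$ with antisymmetric gradient, set
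$$\mathcal F_n(X)=\iint_{x_\pa<\tau_n<y_\pa}X(x)\cdot\mathbf k(y-x)f_j(x)f_j(y)\,dx\,dy-\int_{x_\pa=\tau_n}\zeta_j\Pi X_\pa,\qquad G_n(X)=\int_{\mathcal B_n}\mathfrak g\,X\cdot\nabla u .$$
The proof of Lemma \ref{expand} shows that these integrals converge absolutely. We have the exact identity
\begin{equation}\label{balance}
\mathcal F_n(X)-\mathcal F_{n-1}(X)+\int_{Q_n}X\cdot\Phi=G_n(X).
\end{equation}
Indeed, the kernel $X(x)\cdot\mathbf k(y-x)$ is antisymmetric in $(x,y)$, so the difference of the two double integrals equals $\int_{Q_n}f_jX\cdot\nabla\I f_j$. On the other hand, \eqref{mult} gives $\int_{Q_n}f_jX\cdot\nabla u=\int_{Q_n}\zeta_jX\cdot\nabla\Pi+G_n(X)$. Integrating by parts, with ${\rm div}X=0$, we get \eqref{balance}.

We use \eqref{balance} for constant fields and for the rotations
$$X_{n,e}(x)=\big((x_\perp-\gamma(\tau_n))\cdot e\big)\be-(x_\pa-\tau_n)e,\qquad e\in\be^\perp .$$
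Define the force $P_n\in\R^d$ by $P_n\cdot e=\mathcal F_n(e)$ for $e\in\R^d$, and the torque $M_n\in\be^\perp$ by $M_n\cdot e=\mathcal F_n(X_{n,e})$ for $e\in\be^\perp$. Let $\hat\beta_n$ be the number from Lemma \ref{bubble}(iii) for the ball $\mathcal B_n$, and let $T=NS/2$.

\begin{lemma}\label{expand}
There are convolution operators $\mathcal L$ and $\mathcal M$ on $\mathbb Z$, depending only on $d$, which have summable kernels and inverses with summable kernels, such that
$$(\hat\beta_n,\;T-P_{n,\pa})=\mathcal L(a,b)_n+O(\delta^2)+o(1),\qquad M_n=(\mathcal Mz)_n+O(\delta^2)+o(1).$$
\end{lemma}
\begin{proof}
\emph{Reduction to point masses.} At distance $O(\mu)$ from $\xi_n$, we have $h=\sum_{m\ne n}q_m|\xi_m-\xi_n|^{-N}+o(1)$. This follows from \eqref{point}, since the other chains, the reflected term and the source outside the balls contribute $o(1)$. As $\Lambda_n^\alpha=q_n+o(1)$, Lemma \ref{bubble}(iii) gives
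\begin{equation}\label{d1}
\hat\beta_n=\sum_{m\ne n}q_nq_m|\xi_m-\xi_n|^{-N}-S+o(1).
\end{equation}
Next let $X=e$ or $X=X_{n,e}$, with $|e|=1$. We claim that
\begin{equation}\label{d2}
\mathcal F_n(X)=\sum_{m\le n<m'}q_mq_{m'}X(\xi_m)\cdot\mathbf k(\xi_{m'}-\xi_m)+O(\mu).
\end{equation}
For $x_\pa<\tau_n<y_\pa$, the kernel is bounded by $C(r(x)+|x-y|)|x-y|^{-N-1}$. The integral of this bound against $W_j^p(x)W_j^p(y)$ is at most $C$. To see this, straighten the curve and integrate in $x_\pa$ and $y_\pa$, which leaves $\jap{x_\perp}|x_\perp-y_\perp|^{1-N}+|x_\perp-y_\perp|^{2-N}$; then apply \eqref{conv}. The bound varies by a bounded factor when $x$ or $y$ moves within a ball $\mathcal B$, so in it $f_{\mathcal B}$ may be replaced by $C\one_{\mathcal B}\le CW_j^p$. By \eqref{split}, all terms involving $f_j-f_j^\inn$ are thus $O(\mu^2)$. The integral of $\zeta_j\Pi X_\pa$ is also $O(\mu^2)$. Finally, by \eqref{point}, replacing the sources in $\mathcal B_m$ and $\mathcal B_{m'}$ by point masses costs $O(\mu)l^{-N}$, where $l=m'-m$. There are $l$ pairs for each $l$, and $\sum l^{1-N}<\infty$. This proves \eqref{d2}.

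\emph{The operator $\mathcal L$.} For $m<m'$, write $l=m'-m$, $\bar a=a_m+a_{m'}$ and $\bar b=(b_m+\dots+b_{m'-1})/l$. Then $|\xi_{m'}-\xi_m|=l(1+\bar b+O(\delta^2)+o(1))$. Expanding \eqref{d1} and \eqref{d2} gives the first formula, with
$$\mathcal L(a,b)_n=\Big(\sum_{n\in\{m,m'\}}l^{-N}(\bar a-N\bar b),\ -N\sum_{m\le n<m'}l^{-N-1}\big(\bar a-(N+1)\bar b\big)\Big).$$
Its kernel is summable. For square-summable $(a,b)$,
$$\sum_n(a_n,b_n)\cdot\mathcal L(a,b)_n=\sum_{m<m'}l^{-N}\big[(\bar a-N\bar b)^2+N\bar b^2\big]\ge c\sum_n(a_n^2+b_n^2).$$
Indeed, the terms with $l=1,2$ control $b_n$, $a_n+a_{n+1}$ and $a_n+a_{n+2}$, hence $a_n$. So the symbol of $\mathcal L$ is everywhere invertible, and $\mathcal L^{-1}$ has a summable kernel by Wiener's lemma.

\emph{The operator $\mathcal M$.} The function $X_{n,e}(x)\cdot(\xi_{m'}-\xi_m)$ is constant on the segment $[\xi_m,\xi_{m'}]$. We evaluate it where the segment meets $\{x_\pa=\tau_n\}$. At that point
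$$x_\perp-\gamma(\tau_n)=\frac{(t_{m'}-\tau_n)z_m+(\tau_n-t_m)z_{m'}}{t_{m'}-t_m}+o(1)\,l .$$
Then \eqref{d2} gives the second formula, with
$$(\mathcal Mz)_n=N\sum_{m\le n<m'}l^{-N-2}\big[(m'-n-\tfrac14)z_m+(n+\tfrac14-m)z_{m'}\big].$$
The kernel is summable, and the symbol is
$$\Big(\frac34+\frac14e^{i\theta}\Big)N\sum_{l\ge1}l^{-N-2}\big|1+e^{i\theta}+\dots+e^{i(l-1)\theta}\big|^2 .$$
It never vanishes, so Wiener's lemma applies again.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
For each chain, in its units, set $T(t)=T-\int_{x_\pa<t}\Phi_\pa$, so that $T(t)=T+O(\sigma)$. We will find a configuration such that, for every chain and every $n$,
\begin{gather}
\hat\beta_n=0,\qquad P_{n,\pa}=T(\tau_n),\qquad M_n=-\int_{x_\pa<\tau_n}(x_\perp-\gamma(x_\pa))\Phi_\pa,\label{E1}\\
T(t)\gamma'(t)=v-\int_{x_\pa<t}\Phi_\perp\quad\text{for a.e.\ $t$ and some constant }v\in\be^\perp.\label{E2}
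\end{gather}
We then show that these equations imply $\mathfrak g=0$.

\subsubsection{A fixed point argument}
Given a configuration, define a new one by
\begin{align*}
(\tilde a,\tilde b)&=(a,b)-\mathcal L^{-1}\big(\hat\beta_n,\;T(\tau_n)-P_{n,\pa}\big)_n,\\
\tilde z&=z-\mathcal M^{-1}\Big(M_n+\int_{x_\pa<\tau_n}(x_\perp-\gamma(x_\pa))\Phi_\pa\Big)_n,\\
\tilde\gamma(t)&=\int_0^t\frac1{T(s)}\Big(v-\int_{x_\pa<s}\Phi_\perp\Big)ds,
\end{align*}
where $v$ is determined by $\tilde\gamma(L)=-\frac{2\sigma L}Ke_d$.

By Lemmas \ref{force} and \ref{expand}, the sequences $\tilde a,\tilde b,\tilde z$ are bounded by $C\delta^2+o(1)$. We fix $\delta$ so that $C\delta\le\frac12$; they are then bounded by $\delta$.

By Lemma \ref{force}, $\int_{x_\pa<t}\Phi_\perp$ is $o(\sigma)$ for $t\le L-\sqrt L$, and $O(\sigma)$ for all $t$. Hence $v=-\frac{2T\sigma}Ke_d+o(\sigma)$ and
$$\tilde\gamma'(t)=-\frac{2\sigma}Ke_d-\frac1T\int_{x_\pa<t}\Phi_\perp+o(\sigma).$$
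With $c$ and $C$ from Lemma \ref{force}, we fix $K$ so that $K\ge3+C/T$ and $4/K\le c/T$. Then $|\tilde\gamma'|\le K\sigma$, and
$$\tilde\gamma'\cdot e_d\le-\frac\sigma K\ \text{ for }t\le0,\qquad\tilde\gamma'\cdot e_d\ge-\frac{3\sigma}K\ \text{ for all }t,\qquad\tilde\gamma'\cdot e_d\ge\frac\sigma K\ \text{ for }t\ge2L .$$
It follows that $\tilde\gamma(t)\cdot e_d\ge\frac\sigma K(|t|-8L)$. So $\tilde\gamma$ satisfies \eqref{curve} in the original units, and our map sends $\mathcal K$ into itself.

The map is continuous. Indeed, let a sequence of configurations converge. The function $h$ is the limit of the iterates of Lemma \ref{outer} starting from $0$, at a rate independent of the configuration. For each iterate, the datum $g$ of each ball converges uniformly, and the source $f$ converges a.e.\ and locally boundedly. This follows by induction from Lemma \ref{bubble}(ii) and dominated convergence. The same is then true at the fixed point $h$. So each $\hat\beta_n$ converges, and $u$ and $\I f_j$ converge in $C^1_{loc}$. The functions $\zeta_j$ converge locally uniformly, and their gradients converge weakly-$*$ in $L^\infty_{loc}$. The estimates in the proofs of Lemmas \ref{outer}, \ref{force} and \ref{expand} show that the tails of all the integrals involved are small, uniformly over $\mathcal K$. Hence $P_n$, $M_n$ and the integrals of $\Phi$ converge. Since $\mathcal L^{-1}$ and $\mathcal M^{-1}$ have summable kernels, the new configurations converge.

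The Schauder-Tychonoff theorem now provides a fixed point, which satisfies \eqref{E1} and \eqref{E2}.

\subsubsection{The multipliers vanish}
We already have $\beta_{n,0}=0$. Let $\boldsymbol\beta_n=(\beta_{n,1},\dots,\beta_{n,d})$, and define $\mathbf G_n\in\R^d$ by $\mathbf G_n\cdot e=G_n(e)$. In the variable $y$ of the ball $\mathcal B_n$, $u$ is a multiple of $\I F+g$. By Lemma \ref{bubble}(i), both $\I F+g-U$ and its Laplacian are $O(\mu)$ in $B_2$. So its gradient is $O(\mu)$ in $B_1$. Hence, for some $\theta_n>0$ and every unit vector $e\in\be^\perp$,
\begin{equation}\label{Gn}
\mathbf G_n=\theta_n\big(\boldsymbol\beta_n+o(1)|\boldsymbol\beta_n|\big),\qquad|G_n(X_{n,e})|\le\tfrac13|\mathbf G_n| .
\end{equation}
For the second bound, note that $|X_{n,e}|\le\frac14+\delta+o(1)$ where $|y|\le1$.

Put $D_n=P_{n,\perp}-v+\int_{x_\pa<\tau_n}\Phi_\perp$. This is a bounded sequence. Identity \eqref{balance} for constant fields, together with \eqref{E1}, gives
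\begin{equation}\label{D1}
\mathbf G_{n,\pa}=0,\qquad\mathbf G_{n,\perp}=D_n-D_{n-1}.
\end{equation}
Write $[\tau]=\tau_n-\tau_{n-1}$ and $[\gamma]=\gamma(\tau_n)-\gamma(\tau_{n-1})$, so that $X_{n,e}=X_{n-1,e}-([\gamma]\cdot e)\be+[\tau]e$. By \eqref{balance} and \eqref{E1},
$$G_n(X_{n,e})=e\cdot\Big(T(\tau_{n-1})[\gamma]-\int_{Q_n}(\gamma(\tau_n)-\gamma(x_\pa))\Phi_\pa-[\tau]P_{n-1,\perp}+\int_{Q_n}(\tau_n-x_\pa)\Phi_\perp\Big).$$
By Fubini's theorem and \eqref{E2}, the first two terms in the bracket add up to
$$\int_{\tau_{n-1}}^{\tau_n}T(t)\gamma'(t)\,dt=[\tau]\Big(v-\int_{x_\pa<\tau_{n-1}}\Phi_\perp\Big)-\int_{Q_n}(\tau_n-x_\pa)\Phi_\perp .$$
Therefore $G_n(X_{n,e})=-[\tau]\,D_{n-1}\cdot e$. Combining this with \eqref{Gn} and \eqref{D1}, we obtain
$$(1-\delta)|D_{n-1}|\le\tfrac13|D_n-D_{n-1}|\le\tfrac23\sup_m|D_m| .$$
So $D_n=0$ for all $n$. Hence $\mathbf G_n=0$, and $\boldsymbol\beta_n=0$ by \eqref{Gn}.

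Thus $\mathfrak g=0$ and \eqref{goal} holds. The argument applies to every small $\mu>0$, that is, to every $p=p_0+\kappa\mu^N$ in a right neighbourhood of $p_S(d)$.\hfill\qed

\section{Proof of Corollary \ref{cor1}}
For $d\le2$ every exponent is subcritical. For $d=3$, the range $p\le p_S(3)=5$ is covered by \cite{GS}, and the range $p>5$ by Theorem \ref{thm1}. If $5\le n\le d$, a solution in $\R^n_+$ given by Theorem \ref{thm2} becomes a solution in $\R^d_+=\R^{d-n}\times\R^n_+$ when it is extended as a constant in the first $d-n$ variables.\hfill\qed

\begin{thebibliography}{99}
\bibitem{AMPW} W. Ao, M. Musso, F. Pacard, J. Wei, \emph{Solutions without any symmetry for semilinear elliptic problems}, J. Funct. Anal. 270 (2016).
\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019).
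\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).
\bibitem{BVPV} M.-F. Bidaut-V\'eron, A. Ponce, L. V\'eron, \emph{Isolated boundary singularities of semilinear elliptic equations}, Calc. Var. Partial Differential Equations 40 (2011).
\bibitem{CLZ} Z. Chen, C.-S. Lin, W. Zou, \emph{Monotonicity and nonexistence results to cooperative systems in the half space}, J. Funct. Anal. 266 (2014).
\bibitem{CHZ} Z. Cheng, L.-H. Huang, W. Zou, \emph{Nonexistence of positive solutions stable outside a compact set for the Lane-Emden system in a half-space}, arXiv:2611.10421.
\bibitem{D} E. N. Dancer, \emph{Some notes on the method of moving planes}, Bull. Austral. Math. Soc. 46 (1992).
\bibitem{DFM} M. del Pino, P. Felmer, M. Musso, \emph{Two-bubble solutions in the super-critical Bahri-Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003).
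\bibitem{DFP} L. Dupaigne, A. Farina, T. Petitt, \emph{Liouville-type theorems for the Lane-Emden equation in the half-space and cones}, J. Funct. Anal. 284 (2023), 109906. Lemma numbers refer to arXiv:2207.06049.
\bibitem{DSS} L. Dupaigne, B. Sirakov, Ph. Souplet, \emph{A Liouville-type theorem for the Lane-Emden equation in a half-space}, Int. Math. Res. Not. (2022).
\bibitem{F} A. Farina, \emph{On the classification of solutions of the Lane-Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. 87 (2007).
\bibitem{G} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.
\bibitem{GS} B. Gidas, J. Spruck, \emph{A priori bounds for positive solutions of nonlinear elliptic equations}, Comm. Partial Differential Equations 6 (1981).
\bibitem{LS} Y. Li, Ph. Souplet, \emph{Liouville theorem for monotone solutions of the Lane-Emden system in a half-space}, arXiv:2611.02113.
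\bibitem{LWX} Y. Y. Li, J. Wei, H. Xu, \emph{Multi-bump solutions of $-\Delta u=K(x)u^{\frac{n+2}{n-2}}$ on lattices in $\R^n$}, J. Reine Angew. Math. 743 (2018).
\bibitem{M} A. Malchiodi, \emph{Some new entire solutions of semilinear elliptic equations on $\R^n$}, Adv. Math. 221 (2009).
\bibitem{P} F. Pacard, \emph{Partial regularity for weak solutions of a nonlinear elliptic equation}, Manuscripta Math. 79 (1993).
\bibitem{R} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).
\bibitem{SS} B. Sirakov, Ph. Souplet, \emph{Liouville-type theorems for unbounded solutions of elliptic equations in half-spaces}, arXiv:2002.07247.
\bibitem{WW} K. Wang, J. Wei, \emph{Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems}, Int. Math. Res. Not. (2015).
\end{thebibliography}

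\end{document}
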